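\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\mathcal D}
\newcommand{\nh}[1]{|\!|\!|#1|\!|\!|_h}

\begin{document}

\title[Recovery of Arbitrary Semilinear Terms]{Focusing Waves and the Recovery of Arbitrary Semilinear Terms From Scattering Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct focusing solutions of systems of wave equations
\[
\square u=F(x,u,\nabla u),\qquad x=(x_0,x')\in[0,T]\times\R^n,\quad n\ge2,
\]
where $F$ is an arbitrary smooth function. They differ from a given solution by a wave of arbitrarily small energy, and their gradient takes any prescribed value at a prescribed point.

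We use them to show that the map from the Cauchy data at time $0$ to the Cauchy data at time $T$ determines $F$ everywhere, provided $F(x,u,0)=0$. We assume no null condition, no polynomial or analytic structure, and nothing about growth or support. For a completely general $F$, the map determines $F$ exactly up to a change of the unknown $u\mapsto\Phi(x,u)$, near the graph of each solution and for all values of the gradient. Examples show that $\Phi$ need not be globally defined and that uniqueness fails when $n=1$. For null forms with time dependent coefficients we also prove H\"older stability, with any exponent less than one, from finitely many incident directions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A nonlinear medium reveals its response only at those values of the field, and of its gradient, that some wave attains inside it. Weak waves are easy to control, but they see only small values. Strong waves may be absorbed, or may blow up before they are measured. We show that in two or more space dimensions, waves that focus at a point reach every value of the gradient and survive, whatever the nonlinearity.

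Our starting point is the work of Nathe and S\'a Barreto \cite{NSB}. They showed that scattering data for the scalar equation
\[
\square u=q(x,u)\bigl((\p_{x_0}u)^2-|\nabla_{x'}u|^2\bigr)
\]
determine a coefficient $q$ that is compactly supported in $x$. Nathe \cite{Nat} extended this to systems whose right hand side is a combination of quadratic null forms. Both papers construct geometric optics solutions, justify them by a theorem of Gu\`es \cite{Gue}, and then invert a light ray transform. The construction relies on the null structure of the equation, and the inversion is unstable when the coefficients depend on time.

For terms $f(x,u)$ without derivatives, large oscillatory waves were used earlier by S\'a Barreto and Stefanov \cite{SS}. A different approach is the higher order linearization of Kurylev, Lassas and Uhlmann \cite{KLU}. It applies on curved backgrounds, which we do not consider, and it yields Taylor coefficients of the nonlinearity. See \cite{WZ,UZ} for quadratic derivative terms, \cite{CLZ} for terms that are analytic in $u$, and \cite{LLPT} for stability. Here we treat all smooth semilinear systems in Minkowski space.

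We borrow ideas from several sources. Linearizing about each solution goes back to Isakov \cite{Isa}. Johansson, Nurminen and Salo \cite{JNS} used it to determine a general term $a(x,u)$ in an elliptic equation, up to gauge, near a fixed solution. For the linearized problem we follow the method of Alexakis, Feizmohammadi and Oksanen \cite{AFO}, which Gomes and Oksanen \cite{GO} extended to vector bundles. Nonlinear focusing and absorption were studied as direct problems in \cite{JMR,CR}, and the use of Strichartz estimates to control $\|\nabla u\|_{L^1L^\infty}$ is as in \cite{PS}. The new step is to deform a solution through focusing solutions which keep $u$ fixed at a point and move $\nabla u$ there to an arbitrary value. The gauge cannot change along such a deformation.

We write $x=(x_0,x')=(t,x')$, $\Omega=[0,T]\times\R^n$, where $T>0$ is arbitrary, and
\[
\nabla u=(\p_{x_0}u,\dots,\p_{x_n}u),\qquad u[t]=\bigl(u(t,\cdot),\p_tu(t,\cdot)\bigr).
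\]
The unknown $u$ takes values in $\R^N$, $N\ge1$, and $p=(p_0,\dots,p_n)$, $p_j\in\R^N$, stands for its gradient. We consider
\begin{equation}\label{NLW}
\square u:=\Bigl(-\p_{x_0}^2+\sum_{j=1}^n\p_{x_j}^2\Bigr)u=F(x,u,\nabla u),\qquad F\in C^\infty\bigl(\Omega\times\R^N\times\R^{N(n+1)};\R^N\bigr).
\end{equation}
Unless we say otherwise, a \emph{solution} belongs to $C^\infty(\Omega)$, with no condition at infinity. The linearization of \eqref{NLW} at a solution $u_0$ is
\begin{equation}\label{lin}
Pv=\square v-\sum_{j=0}^nA_j\p_{x_j}v-Bv,\qquad A_j=\p_{p_j}F(x,u_0,\nabla u_0),\quad B=\p_uF(x,u_0,\nabla u_0).
\end{equation}

By a \emph{family} we mean Cauchy data $f_\sigma(x')$, with $\sigma$ in an open subset of a Euclidean space, that are smooth in $(\sigma,x')$ and independent of $\sigma$ for $x'$ outside a compact set. We use three standard facts about the Cauchy problem, in both directions of time.
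\begin{enumerate}
\item[(C1)] If the Cauchy data of two solutions at time $s$ agree outside a closed set $K$, the solutions agree where $\operatorname{dist}(x',K)>|t-s|$.
\item[(C2)] If $u_0$ is a solution and $g\in C_0^\infty$, then \eqref{NLW} has a local smooth solution with $u[s]=u_0[s]+g$. It continues as long as $u-u_0$ and $\nabla(u-u_0)$ stay bounded.
\item[(C3)] If $f_\sigma$ is a family, the set of $\sigma$ for which there is a solution with $u[s]=f_\sigma$ is open, and this solution is smooth in $(\sigma,x)$.
\end{enumerate}
See \cite[Chapter 6]{HorN} for (C1) and (C2). By (C1), the equation for $u-u_0$ can be cut off for large $|x'|$. Then (C3) follows from (C2) and the implicit function theorem in $C([0,T];H^{k+1})\cap C^1([0,T];H^k)$, applied for every $k>n/2$.

Fix an integer $m>n/2$. For $0<h\le1$, a function $\phi$ on $\R^n$ and Cauchy data $g=(g_0,g_1)$, set
\[
\|\phi\|_{m,h}^2=\|\phi(h\,\cdot)\|_{H^m}^2=\sum_{|\alpha|\le m}h^{2|\alpha|-n}\|\p^\alpha\phi\|_{L^2}^2,\qquad \nh g=\|(g_0,\nabla_{x'}g_0,g_1)\|_{m,h}.
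\]
Bounded sets for $\nh\cdot$ contain data whose gradient has size one on a ball of radius $h$. Our construction is the following.

\begin{theorem}\label{main}
Let $n\ge2$ and let $u_0$ be a solution of \eqref{NLW}. Let $s\in[0,T]$, let $K\subset\R^n$ be compact, and let $\rho>0$ be arbitrary. There exist $h_0,C>0$ such that, for $0<h\le h_0$ and all smooth $g$ supported in $K$ with $\nh g\le\rho$, equation \eqref{NLW} has a unique solution with $u[s]=u_0[s]+g$. It has the form
\[
u=u_0+v+h^{1/6}\mathcal E,\qquad \sup_{t\in[0,T]}\bigl(\nh{v[t]}+\nh{\mathcal E[t]}\bigr)\le C,
\]
where $Pv=0$ and $v[s]=g$.
\end{theorem}

We will apply it as follows. Given $y\in\Omega$ and $p\in\R^{N(n+1)}$, put $a=p-\nabla u_0(y)$ and
\begin{equation}\label{gh}
g_h(x')=\chi\Bigl(\frac{x'-y'}h\Bigr)\Bigl(\sum_{j=1}^n(x_j-y_j)a_j,\ a_0\Bigr),
\end{equation}
where $\chi\in C_0^\infty(\{|x'|<1\})$ equals $1$ near $0$. Then $\nh{g_h}\le C|a|$. Taking $s=y_0$ and $h$ small, we obtain a solution on all of $\Omega$ with $u(y)=u_0(y)$ and $\nabla u(y)=p$.

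\subsection{The Inverse Problem}

Let $\D_F$ be the set of initial data $u[0]$ of solutions of \eqref{NLW}, and define
\[
S_F:\D_F\to C^\infty(\R^n;\R^{2N}),\qquad S_F(u[0])=u[T].
\]
If $F$ is supported in a compact subset of the interior of $\Omega$ in the variable $x$, as in \cite{NSB}, then $S_F$ is the scattering map from incoming to outgoing free waves. We say that $F_1$ and $F_2$ \emph{have the same scattering data} if
\[
S_{F_1}=S_{F_2}\quad\text{on }\D:=\D_{F_1}\cap\D_{F_2}.
\]
We do not assume that the two domains are equal. The solution of the $j$-th equation with initial data $f$ is denoted by $u_j^f$.

\begin{theorem}\label{inverse}
Let $n\ge2$, and suppose that $F_1(x,u,0)=F_2(x,u,0)=0$ for all $(x,u)$. If $F_1$ and $F_2$ have the same scattering data, then $F_1=F_2$ on $\Omega\times\R^N\times\R^{N(n+1)}$.
\end{theorem}

Without the condition at $p=0$ there is an obstruction to uniqueness.

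\begin{definition}
A gauge from $F_1$ to $F_2$ on a relatively open set $\mathcal O\subset\Omega\times\R^N$ is a smooth map $\Phi:\mathcal O\to\R^N$ such that $(x,u)\mapsto(x,\Phi(x,u))$ is a diffeomorphism onto its image,
\begin{equation}\label{bdry}
\Phi(x,u)=u\quad\text{and}\quad\p_{x_0}\Phi(x,u)=0\quad\text{when }x_0\in\{0,T\},
\end{equation}
and, for all $(x,u)\in\mathcal O$ and all $p\in\R^{N(n+1)}$,
\begin{equation}\label{gauge}
F_2\bigl(x,\Phi,\nabla_x\Phi+\Phi_up\bigr)=\Phi_uF_1(x,u,p)+\square_x\Phi+\sum_{j=0}^n\epsilon_j\bigl(2(\p_{x_j}\Phi_u)p_j+\Phi_{uu}(p_j,p_j)\bigr).
\end{equation}
Here $\epsilon_0=-1$ and $\epsilon_j=1$ for $j\ge1$.
\end{definition}

By the chain rule, if the graph of $u_1^f$ lies in $\mathcal O$, then $\Phi(x,u_1^f(x))$ solves the second equation and has the same Cauchy data as $u_1^f$ at times $0$ and $T$. This is the only obstruction.

\begin{theorem}\label{general}
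Let $n\ge2$ and let $F_1,F_2$ be arbitrary smooth nonlinearities.
\begin{enumerate}
\item[(i)] They have the same scattering data if and only if, for every $f\in\D$, there is a gauge from $F_1$ to $F_2$ on a neighborhood of the graph of $u_1^f$.
\item[(ii)] Suppose that for both equations, all smooth Cauchy data at any time $s\in[0,T]$ give a solution on $\Omega$. Then they have the same scattering data if and only if there is a gauge on all of $\Omega\times\R^N$ for which every $\Phi(x,\cdot)$ is a diffeomorphism of $\R^N$.
\end{enumerate}
\end{theorem}

In Section \ref{examples} we show that Theorem \ref{inverse} is false for $n=1$, and that part (i) cannot be improved in either of two natural ways. Even if $\D_{F_1}=\D_{F_2}$, the gauges along different solutions need not fit together. There may also be an open set of points $(x,u)$ over which $F$ can be changed without changing any solution.

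For the equations of \cite{NSB,Nat}, far fewer data suffice and the recovery is stable. Let $\langle\xi,\eta\rangle_M=\sum_j\epsilon_j\xi_j\eta_j$, and call $\xi$ null if $\langle\xi,\xi\rangle_M=0$. A \emph{null form} is a nonlinearity $F=Q(x,u)(p,p)$, with $Q(x,u)$ symmetric and bilinear, such that $Q(a\otimes\xi,a\otimes\xi)=0$ for all $a\in\R^N$ and all null $\xi$. Fix a basis $\xi^0,\dots,\xi^n$ of $\R^{n+1}$ consisting of null vectors. For $c\in\R^N$ consider the incident waves
\begin{equation}\label{inc}
u_{inc}=c+\varphi(x\cdot\xi^i)+\psi(x\cdot\xi^j),\qquad i<j,\quad\varphi,\psi\in C_0^\infty(\R;\R^N).
\end{equation}

\begin{theorem}\label{stable}
Let $K$ be a compact subset of the interior of $\Omega$, let $\mathcal Q$ be a set of null forms whose coefficients are supported in $K\times\R^N$ and bounded in $C^\infty$, and let $c\in\R^N$. There is $\eps_0>0$ such that $u_{inc}[0]\in\D_Q$ whenever $Q\in\mathcal Q$ and $\|\varphi\|_{C^{m+1}}+\|\psi\|_{C^{m+1}}\le\eps_0$. For $Q_1,Q_2\in\mathcal Q$, let $\delta$ be the supremum over these waves of
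\[
\|S_{Q_1}(u_{inc}[0])-S_{Q_2}(u_{inc}[0])\|_{L^2\times L^2}.
\]
Then for every $0<\theta<1$ there is a constant $C_\theta$, independent of $Q_1,Q_2\in\mathcal Q$, such that
\[
\sup_x|Q_1(x,c)-Q_2(x,c)|\le C_\theta\,\delta^\theta.
\]
For null forms of the type $\sum_{k,l}q_{kl}(x,u)\langle\nabla u^k,\nabla u^l\rangle_M$, the single pair $(i,j)=(0,1)$ suffices.
\end{theorem}

Thus two directions determine the coefficient $q$ of \cite{NSB}. One direction does not, since $c+\varphi(x\cdot\xi)$ solves every null form equation when $\xi$ is null. We do not prove a stability estimate for general $F$.

We now deduce Theorems \ref{inverse} and \ref{general} from Theorem \ref{main} and a local statement which is proved in Section \ref{linear}. Given $f\in\D$ and $y\in\Omega$, solve the first equation with data $u_1^f[y_0]+(z\chi(\cdot-y'),0)$ at time $y_0$, for small $z\in\R^N$, and write the initial data of this solution as $f+k_z$. By (C1) and (C3) this is a family in $\D$, and $\p_zu_1^{f+k_z}(y)=I$. Hence
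\begin{equation}\label{fill}
(x,z)\mapsto\bigl(x,u_1^{f+k_z}(x)\bigr)\quad\text{is a local diffeomorphism at }(y,0).
\end{equation}

\begin{prop}\label{germ}
Suppose that $F_1$ and $F_2$ have the same scattering data. To each $f\in\D$ and $y\in\Omega$ one can assign a germ $\Phi_{f,y}$, at $(y,u_1^f(y))$, of a smooth map $\Omega\times\R^N\to\R^N$ with invertible $u$-derivative, so that the following holds. If $\Phi$ represents $\Phi_{f,y}$ and $f_\sigma$ is any family with $f_{\sigma_0}=f$, then for all $(\sigma,x)$ near $(\sigma_0,y)$,
\begin{equation}\label{conj}
u_2^{f_\sigma}(x)=\Phi\bigl(x,u_1^{f_\sigma}(x)\bigr),
\end{equation}
and $\Phi$ represents $\Phi_{f_\sigma,x}$.
\end{prop}

The last assertion has the following consequence, since a locally constant function on an interval is constant. For a family $f_\sigma\in\D$ parametrized by an interval,
\begin{equation}\label{const}
u_1^{f_\sigma}(y)\text{ is independent of }\sigma\quad\Longrightarrow\quad\Phi_{f_\sigma,y}\text{ is independent of }\sigma.
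\end{equation}

\begin{lemma}\label{allp}
In the setting of Proposition \ref{germ}, let $n\ge2$ and let $\Phi$ represent $\Phi_{f,y}$. Then \eqref{bdry} and \eqref{gauge} hold for all $(x,u)$ in a neighborhood of $(y,u_1^f(y))$ and all $p$.
\end{lemma}

\begin{proof}
Fix $p$ and define $g_h$ by \eqref{gh} with $u_0=u_1^f$. By Theorem \ref{main}, for small $h$ and all $\sigma\in(-2,2)$ the first equation has a solution $u_\sigma$ with
\[
u_\sigma[y_0]=u_1^f[y_0]+\sigma g_h.
\]
Set $f_\sigma=u_\sigma[0]$. Then $f_\sigma-f$ is supported in $\{|x'-y'|\le1+T\}$, and $\nh{f_\sigma-f}\le C$ with $C$ independent of $h$ and $\sigma$. We apply Theorem \ref{main} again, now to the second equation, with background $u_2^f$, $s=0$ and $\rho=C$. It shows that $f_\sigma\in\D$ for all $\sigma\in(-2,2)$ if $h$ is small enough. Fix such an $h$.

By (C3), $f_\sigma$ is a family, and $u_\sigma(y)=u_1^f(y)$ for all $\sigma$. So \eqref{const} shows that $\Phi$ represents $\Phi_{f_1,y}$, and therefore
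\[
u_2^{f_1}(x)=\Phi\bigl(x,u_1^{f_1}(x)\bigr)\quad\text{for $x$ near }y.
\]
Apply $\square$ to this identity and evaluate at $y$. Since $\nabla u_1^{f_1}(y)=p$, we obtain \eqref{gauge} at $(y,u_1^f(y),p)$, for every $p$.

By \eqref{fill}, every nearby point $(x,u)$ has the form $(x,u_1^{f+k_z}(x))$ with $z$ small, and $\Phi$ represents $\Phi_{f+k_z,x}$ there. What we just proved then gives \eqref{gauge} at $(x,u,p)$ for every $p$.

Finally, $u_1^{f+k_z}$ and $u_2^{f+k_z}$ have the same Cauchy data at $t=0$ and $t=T$. At these times \eqref{conj} and \eqref{fill} give $\Phi=u$, hence $\Phi_u=I$. The $t$-derivative of \eqref{conj} then gives $\p_{x_0}\Phi=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{inverse}]
Fix $y\in\Omega$ and $c\in\R^N$. Constants solve both equations, so $f=(c,0)\in\D$. Let $f_\sigma=(c+\sigma\tilde\chi,0)$, $\sigma\in\R^N$, where $\tilde\chi\in C_0^\infty$ equals $1$ on $\{|x'-y'|\le T+1\}$. For small $\sigma$, (C1) gives $u_1^{f_\sigma}=u_2^{f_\sigma}=c+\sigma$ when $|x'-y'|<1$. By \eqref{conj}, $\Phi_{f,y}$ is the germ of $\Phi(x,u)=u$. Lemma \ref{allp} now says that $F_2(y,c,p)=F_1(y,c,p)$ for all $p$.
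\end{proof}

Note that $\nh g\le C$ implies $\|g\|_{H^1\times L^2}\le Ch^{n/2}$. So for any $\eps>0$ the same proof works when $\D$ is replaced by the set of its elements $(c,0)+g$ with $g\in C_0^\infty$ and $\|g\|_{H^1\times L^2}<\eps$. Theorem \ref{inverse} therefore needs only data of arbitrarily small energy.

\begin{proof}[Proof of Theorem \ref{general}]
We have already seen that the conditions are sufficient. Suppose that the scattering data are the same.

(i) By Proposition \ref{germ}, $\Omega$ is covered by relatively open sets $U_i$, each with a map $\Phi^i$ that represents $\Phi_{f,x}$ for all $x\in U_i$. Let $\chi_i(x)$ be a subordinate locally finite partition of unity. Then $\Phi=\sum\chi_i\Phi^i$ is defined near the graph of $u_1^f$ and represents every $\Phi_{f,x}$. By Lemma \ref{allp} it satisfies \eqref{bdry} and \eqref{gauge} on
\[
\mathcal O=\{(x,u):|u-u_1^f(x)|<r(x)\}
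\]
for some positive continuous function $r$. We decrease $r$ so that $\|\Phi_u(x,u_1^f(x))^{-1}\Phi_u(x,u)-I\|<\frac12$ on $\mathcal O$. Then each $\Phi(x,\cdot)$ is injective, and $\Phi$ is a gauge.

(ii) We claim that $u_1^f(y)=u_1^{f'}(y)$ implies $u_2^f(y)=u_2^{f'}(y)$. By (C1) we may change $f'$ far from $y'$ and assume that $f'-f$ has compact support. For $\sigma\in\R$, let $f_\sigma$ be the initial data of the solution of the first equation whose data at time $y_0$ are $(1-\sigma)u_1^f[y_0]+\sigma u_1^{f'}[y_0]$. This is a family in $\D$ joining $f$ to $f'$, and $u_1^{f_\sigma}(y)$ is constant. The claim follows from \eqref{const} and \eqref{conj}.

Thus $\Phi(y,u_1^f(y))=u_2^f(y)$ defines a map on all of $\Omega\times\R^N$. By \eqref{fill} and \eqref{conj} it represents every germ $\Phi_{f,y}$. Hence it is smooth and satisfies \eqref{bdry} and \eqref{gauge}. Exchanging the two equations produces its inverse.
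\end{proof}

\section{From Linear Waves to Focusing Solutions of \eqref{NLW}}

The approximate solution in Theorem \ref{main} is $u_0+v$. The error it leaves in the equation has size one near a focus, but dispersion makes the time integral of this error small.

Let $K'=\{x':\operatorname{dist}(x',K)\le T\}$. We write $u=u_0+w$ and $W=(w,\nabla w)$, so that $\nh{w[t]}=\|W(t)\|_{m,h}$. By (C1), $w(t,\cdot)$ is supported in $K'$. Equation \eqref{NLW} becomes
\begin{equation}\label{eqw}
Pw=R(x,W),\qquad w[s]=g,
\end{equation}
where $R$ is smooth, $R(x,0)=0$ and $\p_WR(x,0)=0$. All constants in this section are independent of $h\in(0,1]$.

\subsection{Semiclassical Sobolev Spaces}

Sobolev's inequality applied to $\phi(h\,\cdot)$ gives
\begin{equation}\label{sob}
\|\phi\|_{L^\infty}\le C\|\phi\|_{m,h}.
\end{equation}
We also need a version of Moser's estimate.

\begin{lemma}\label{moser}
For every $\rho'>0$ there is $C$ such that, if $W(x')$ is smooth and supported in $K'$ and $\|W\|_{L^\infty}\le\rho'$, then
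\[
\|R(t,\cdot,W)\|_{m,h}\le C\|W\|_{L^\infty}\|W\|_{m,h},\qquad t\in[0,T].
\]
\end{lemma}

\begin{proof}
Let $Z=W(h\,\cdot)$. A derivative of order at most $m$ of $R(t,hx',Z(x'))$ is a sum of terms
\[
h^{|\beta|}(\p_{x'}^\beta\p_W^kR)(t,hx',Z)\bigl(\p^{\alpha_1}Z,\dots,\p^{\alpha_k}Z\bigr),\qquad|\alpha_1|+\dots+|\alpha_k|\le m.
\]
Such a term is bounded by $C|Z|^2$ if $k=0$, and by $C|Z||\p^{\alpha_1}Z|$ if $k=1$. If $k\ge2$, the inequalities of H\"older and Gagliardo--Nirenberg bound its $L^2$ norm by $C\|Z\|_{L^\infty}^{k-1}\|Z\|_{H^m}$. In every case the $L^2$ norm is at most $C\|Z\|_{L^\infty}\|Z\|_{H^m}$.
\end{proof}

\subsection{Energy and Strichartz Estimates}

\begin{lemma}\label{energy}
Let $n\ge2$. There is $C_0\ge1$ such that, for every compact interval $I\subset[0,T]$ containing $s$ and every smooth $w$ on $I\times\R^n$ supported in $I\times K'$,
\begin{equation}\label{est}
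\sup_{t\in I}\|W(t)\|_{m,h}+h^{-1/6}\int_I\|W(t)\|_{L^\infty}\,dt\le C_0\Bigl(\|W(s)\|_{m,h}+\int_I\|Pw(t)\|_{m,h}\,dt\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
Let $Y$ be the quantity in parentheses on the right. The usual energy inequality, applied to each $h^{|\alpha|}\p_{x'}^\alpha w$, gives
\[
\|W(t)\|_{m,h}\le C\Bigl(\|W(s)\|_{m,h}+\Bigl|\int_s^t\|\square w(\tau)\|_{m,h}\,d\tau\Bigr|\Bigr).
\]
By the Leibniz rule, $\|\square w-Pw\|_{m,h}\le C\|W\|_{m,h}$. Gronwall's inequality then yields
\begin{equation}\label{en}
\sup_I\|W\|_{m,h}+\int_I\|\square w\|_{m,h}\,dt\le CY.
\end{equation}

For $n\ge2$ we have the Strichartz estimate \cite{Str,KT}
\[
\|e^{\pm it|D|}\phi\|_{L^6(\R^{1+n})}\le C\|\phi\|_{\dot H^\gamma},\qquad\gamma=\frac{2n-1}6.
\]
Since $m-\gamma>n/6$, Sobolev embedding gives $\|e^{\pm it|D|}\phi\|_{L^6(\R;L^\infty)}\le C\|\phi\|_{H^m}$. Rescaling $x$ by $h$, we get
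\[
\|e^{\pm it|D|}\phi\|_{L^6(\R;L^\infty)}\le Ch^{1/6}\|\phi\|_{m,h}.
\]
The gradient of a free wave is obtained from its gradient at time $s$ by applying $e^{\pm i(t-s)|D|}$ and Riesz transforms, and the latter are uniformly bounded for $\|\cdot\|_{m,h}$. So Duhamel's formula, Minkowski's inequality and \eqref{en} give
\[
\int_I\|\nabla w\|_{L^\infty}\,dt\le T^{5/6}\|\nabla w\|_{L^6(I;L^\infty)}\le Ch^{1/6}Y.
\]
Finally, $\|w\|_{L^2}\le h^{n/2}\|W\|_{m,h}$, and so by \eqref{sob} and \eqref{en},
\[
\|w(t)\|_{L^\infty}\le C\|w(t)\|_{L^2}^{\frac2{n+2}}\|\nabla_{x'}w(t)\|_{L^\infty}^{\frac n{n+2}}\le Ch^{\frac n{n+2}}Y\le Ch^{1/6}Y.\qedhere
\]
\end{proof}

\subsection{The Proof of Theorem \ref{main}}

Let $I\ni s$ be a compact interval on which the solution of \eqref{eqw} exists and satisfies $\|W(t)\|_{m,h}\le2C_0\rho$. By \eqref{sob} and Lemma \ref{moser},
\begin{equation}\label{boot}
\|Pw(t)\|_{m,h}\le C_1\|W(t)\|_{L^\infty}\le C_2,\qquad t\in I,
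\end{equation}
where $C_1$ and $C_2$ depend on $\rho$ but not on $h$, $g$ or $I$. Inserting the bound $C_2$ in \eqref{est}, we find
\[
\int_I\|W\|_{L^\infty}\,dt\le C_0(\rho+C_2T)h^{1/6}.
\]
The first inequality in \eqref{boot} now gives
\begin{equation}\label{small}
\int_I\|Pw\|_{m,h}\,dt\le C_3h^{1/6},\qquad C_3=C_0C_1(\rho+C_2T).
\end{equation}
Choose $h_0\le1$ with $C_3h_0^{1/6}\le\rho/2$. For $h\le h_0$, a second application of \eqref{est} improves the assumed bound to $\sup_I\|W\|_{m,h}\le\frac32C_0\rho$. By continuity, \eqref{sob} and (C2), we may take $I=[0,T]$. Uniqueness follows from (C1).

The bound on $v$ is \eqref{est}. The difference $w-v=h^{1/6}\mathcal E$ has zero data at time $s$ and $P(w-v)=Pw$, so the bound on $\mathcal E$ follows from \eqref{est} and \eqref{small}. \qed

\section{From the Linearized Equation to the Gauge}\label{linear}

In the first two subsections $P=\square-\sum A_j\p_{x_j}-B$ has arbitrary smooth real $N\times N$ matrix coefficients on $\Omega$. For every $r\in\R$, compactly supported data in $H^r\times H^{r-1}$ at any time give a unique compactly supported solution in
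\[
X^r=C([0,T];H^r)\cap C^1([0,T];H^{r-1}),
\]
and supports propagate with speed at most one. The method is that of \cite{AFO}; see also \cite{AS} for unique continuation outside a cone in Minkowski space. We give the proofs because our data are Cauchy data on a slab and our coefficients have no symmetry.

\subsection{Unique Continuation Outside a Double Cone}

For $y\in\Omega$ let
\[
\Gamma_y=\{x\in\Omega:|x'-y'|\le|x_0-y_0|\}.
\]

\begin{lemma}\label{cone}
Let $w\in X^r$ be compactly supported, with $Pw=0$. If $w[0]$ and $w[T]$ are supported in the corresponding time slices of $\Gamma_y$, then $w$ is supported in $\Gamma_y$.
\end{lemma}

\begin{proof}
Translate coordinates so that $y=0$. Let $Z=\operatorname{supp}w$, and choose $L$ with $|t|<L$ and $|x'|<L$ on $Z$. If the lemma fails, then
\[
\lambda=\max_Z\frac{|x'|^2-t^2}{L^2-t^2}\in(0,1).
\]
Let the maximum be attained at $\bar x\in Z$. Since $\bar x\notin\Gamma_y$, the hypothesis and finite speed of propagation show that $\bar x$ is an interior point of the slab. Put
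\[
\Psi(x)=|x'|^2-(1-\lambda)t^2-\lambda L^2.
\]
Then $\Psi(\bar x)=0$, and $w=0$ where $\Psi>0$. For each $\omega\in\mathbb S^{n-1}$ there is $b\in\R$ with
\begin{equation}\label{convex}
\Psi\bigl(\bar x+s(1,\omega)\bigr)=bs+\lambda s^2.
\end{equation}
So every light ray through $\bar x$ meets $\{\Psi>0\}$ arbitrarily close to $\bar x$. The principal part of $P$ is the scalar operator $\square$. Hence the wave front set of $w$ consists of null covectors and is invariant under the null bicharacteristic flow, see \cite[Section 26.1]{Hor4} and, for systems, \cite{Den}. It follows that $w$ is smooth near $\bar x$.

We now use H\"ormander's uniqueness theorem \cite[Section 28.3]{Hor4} in the following form. Suppose that $\Psi(\bar x)=0$, that $\nabla\Psi(\bar x)$ is not null, and that the Hessian of $\Psi$ at $\bar x$ is positive on the nonzero null vectors tangent to $\{\Psi=0\}$. If $w$ is smooth, $|\square w|\le C(|w|+|\nabla w|)$, and $w=0$ in $\{\Psi>0\}$ near $\bar x$, then $w=0$ near $\bar x$. This holds for vector valued $w$, because the Carleman estimates for the components can be added.

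In our case $\langle\nabla\Psi,\nabla\Psi\rangle_M=4(|x'|^2-(1-\lambda)^2t^2)\ge4\lambda L^2$ at $\bar x$, and \eqref{convex} gives the condition on the Hessian. Thus $\bar x\notin Z$, a contradiction.
\end{proof}

\subsection{Point Values of Linear Waves}

\begin{prop}\label{point}
Let $P_1$ and $P_2$ be two such operators. For $g\in C_0^\infty$ let $v_i^g$ solve $P_iv_i^g=0$, $v_i^g[0]=g$. Suppose that $v_1^g[T]=v_2^g[T]$ for all $g$. Then for every $y\in\Omega$ there is an invertible matrix $G(y)$ such that
\[
v_2^g(y)=G(y)v_1^g(y)\quad\text{for all }g\in C_0^\infty.
\]
\end{prop}

\begin{proof}
The transpose $P^\top w=\square w+\sum\p_{x_j}(A_j^\top w)-B^\top w$ is an operator of the same type as $P$. For a compactly supported solution of $P^\top w=0$, set
\[
w\{t\}=\bigl(\p_tw-A_0^\top w,\,-w\bigr)(t,\cdot).
\]
The map $w[t]\mapsto w\{t\}$ is invertible and preserves supports. If $Pv=0$ and $v$ is smooth, integration by parts shows that the distributional pairing $\langle w\{t\},v[t]\rangle$ is independent of $t$.

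Let $r=(1-n)/2$ and $e\in\R^N$. Since $\delta_{y'}\in H^{r-1}$, there is $w_2\in X^r$ with
\[
P_2^\top w_2=0,\qquad w_2[y_0]=(0,e\,\delta_{y'}),
\]
and it is supported in $\Gamma_y$. Let $w_1\in X^r$ solve $P_1^\top w_1=0$ with $w_1\{0\}=w_2\{0\}$, where $w_i\{t\}$ is formed with the coefficients of $P_i$. Then for all $t$ and $g$,
\begin{equation}\label{pair}
\langle w_1\{t\},v_1^g[t]\rangle=\langle w_2\{t\},v_2^g[t]\rangle=e\cdot v_2^g(y).
\end{equation}
As $g$ varies, $v_1^g[T]=v_2^g[T]$ runs through all of $C_0^\infty$. Therefore $w_1\{T\}=w_2\{T\}$. By Lemma \ref{cone}, $w_1$ is supported in $\Gamma_y$, and so $w_1[y_0]$ is supported at the point $y'$.

A nonzero distribution of order exactly $d$ supported at a point belongs to $H^s$ only if $s<-n/2-d$. Since $w_1[y_0]\in H^{(1-n)/2}\times H^{-(1+n)/2}$, we conclude that $w_1[y_0]=(0,e'\delta_{y'})$ for some $e'\in\R^N$. At $t=y_0$, \eqref{pair} becomes $e'\cdot v_1^g(y)=e\cdot v_2^g(y)$. Letting $e$ run through the standard basis gives the rows of $G(y)$. This matrix is invertible because $v_2^g(y)$ takes every value in $\R^N$.
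\end{proof}

\subsection{The Proof of Proposition \ref{germ}}

Let $\tilde f\in\D$ and $g\in C_0^\infty$. By (C3), $\tilde f+\eps g\in\D$ for small $\eps$, and we may differentiate the identity $S_{F_1}(\tilde f+\eps g)=S_{F_2}(\tilde f+\eps g)$ at $\eps=0$. So the linearizations \eqref{lin} of the two equations at $u_1^{\tilde f}$ and $u_2^{\tilde f}$ satisfy the hypothesis of Proposition \ref{point}. Let $G_{\tilde f}(x)$ be the resulting matrices.

Given $f$ and $y$, we use \eqref{fill} to define the germ $\Phi_{f,y}$ by
\[
u_2^{f+k_z}(x)=\Phi_{f,y}\bigl(x,u_1^{f+k_z}(x)\bigr).
\]
Let $f_\sigma$ be a family with $f_{\sigma_0}=f$. For $(z,\sigma)$ near $(0,\sigma_0)$ we have $f_\sigma+k_z\in\D$, and we set
\[
U_i(x,z,\sigma)=u_i^{f_\sigma+k_z}(x),\qquad i=1,2.
\]
The first derivatives of $U_1$ and $U_2$ with respect to any one of the parameters solve the respective linearized equations, with the same initial data in $C_0^\infty$. Hence
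\begin{equation}\label{dU}
\p_zU_2=G\,\p_zU_1,\qquad\p_\sigma U_2=G\,\p_\sigma U_1,\qquad G=G_{f_\sigma+k_z}(x).
\end{equation}
Since $\p_zU_1(y,0,\sigma_0)=I$, we may use $(x,U_1,\sigma)$ as local coordinates and write $U_2=\Phi(x,U_1,\sigma)$, with $\Phi$ smooth on a convex neighborhood of $(y,u_1^f(y),\sigma_0)$. The first identity in \eqref{dU} gives $\Phi_u=G$, which is invertible. The second then gives $\p_\sigma\Phi=0$. So $\Phi$ does not depend on $\sigma$, and setting $\sigma=\sigma_0$ shows that it represents $\Phi_{f,y}$. Taking $z=0$ proves \eqref{conj}.

Now fix $(\sigma_1,x_1)$ near $(\sigma_0,y)$. We apply \eqref{conj} at $(f_{\sigma_1},x_1)$ to the family $z\mapsto f_{\sigma_1}+k_z$. It shows that $\Phi_{f_{\sigma_1},x_1}$ and $\Phi$ agree at the points $(x,U_1(x,z,\sigma_1))$ with $(x,z)$ near $(x_1,0)$. Since $\p_zU_1$ is invertible, these points fill a neighborhood of $(x_1,u_1^{f_{\sigma_1}}(x_1))$. Thus $\Phi$ represents $\Phi_{f_{\sigma_1},x_1}$. \qed

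\section{Stable Recovery of Null Forms}

We use a second order linearization at the constant solution $c$, in the spirit of \cite{KLU,LLPT}. Small perturbations of constants also appear in \cite{Nat}. Pairing the scattered wave with outgoing plane waves in all directions gives the whole Fourier transform of the coefficients, including the timelike frequencies that the light ray transform misses.

\begin{proof}[Proof of Theorem \ref{stable}]
Write $\xi=\xi^i$, $\eta=\xi^j$ and $v=\varphi(x\cdot\xi)+\psi(x\cdot\eta)$, and assume first that $\|\varphi\|_{C^{m+1}}+\|\psi\|_{C^{m+1}}\le1$. Then $c+\eps v+w$ solves \eqref{NLW} with the initial data of $c+\eps v$ if and only if
\[
w=\square^{-1}\bigl[Q(x,c+\eps v+w)(\eps\nabla v+\nabla w,\eps\nabla v+\nabla w)\bigr],
\]
where $\square^{-1}$ solves the wave equation with zero initial data. Only the values of $v$ near $K$ matter here. Since $m>n/2$, the right side is a smooth map of $(\eps,w)\in\R\times X^{m+1}$ into $X^{m+1}$. It vanishes to second order at $0$, and each of its derivatives is bounded on bounded sets, uniformly in $v$ and $Q\in\mathcal Q$. The contraction principle gives a uniform $\eps_0>0$ and a solution for $|\eps|\le\eps_0$, which is smooth by (C2), with
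\[
w=O(\eps^2),\qquad\|\p_\eps^kw\|_{X^{m+1}}\le C_k\quad\text{for all }k.
\]

Let $w_1,w_2$ correspond to $Q_1,Q_2$, and set $d=\p_\eps^2(w_1-w_2)|_{\eps=0}$. By the null condition,
\[
\square d=4(Q_1-Q_2)(x,c)\bigl(\varphi'(x\cdot\xi)\otimes\xi,\ \psi'(x\cdot\eta)\otimes\eta\bigr),\qquad d[0]=0.
\]
The function $\eps\mapsto(w_1-w_2)[T]\in L^2\times L^2$ is bounded by $\delta\le C$ on $[-\eps_0,\eps_0]$, and its $k$-th derivative is bounded by a constant. The Landau--Kolmogorov inequality gives $\|d[T]\|_{L^2\times L^2}\le C_k\delta^{1-2/k}$ for $k\ge3$. For null $\zeta$, Green's formula reads
\[
\int_\Omega e^{-ix\cdot\zeta}\,\square d\,dx=-\int_{t=T}e^{-ix\cdot\zeta}(\p_t+i\zeta_0)d\,dx',
\]
and $d$ is supported in a fixed compact set. By bilinearity we obtain, for all complex valued $\varphi,\psi\in C_0^\infty$,
\begin{equation}\label{bil}
\Bigl|\int e^{-ix\cdot\zeta}(Q_1-Q_2)(x,c)(\varphi'\otimes\xi,\psi'\otimes\eta)\,dx\Bigr|\le C_k\delta^{1-2/k}(1+|\zeta|)\|\varphi\|_{C^{m+1}}\|\psi\|_{C^{m+1}}.
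\end{equation}

The null vectors $\xi$ and $\eta$ are independent, so $\langle\xi,\eta\rangle_M\ne0$. Their span contains a vector $e$ with $\langle e,e\rangle_M=-1$, and its Minkowski orthogonal complement is spacelike. Given $\kappa\in\R^{n+1}$, let $\kappa^\perp$ be its component in this complement. Then $\zeta=\kappa^\perp+\langle\kappa^\perp,\kappa^\perp\rangle_M^{1/2}e$ is null, and
\[
\kappa=\alpha\xi+\beta\eta+\zeta,\qquad|\alpha|+|\beta|+|\zeta|\le C|\kappa|.
\]
For unit vectors $a,b\in\R^N$ put $q(x)=(Q_1-Q_2)(x,c)(a\otimes\xi,b\otimes\eta)$. Choose $\varphi,\psi$ with $\varphi'(\tau)=ae^{-i\alpha\tau}$ and $\psi'(\tau)=be^{-i\beta\tau}$ on a fixed interval containing $x\cdot\xi$ and $x\cdot\eta$ for $x\in K$, and with $C^{m+1}$ norms at most $C(1+|\kappa|)^m$. Then \eqref{bil} gives
\[
|\hat q(\kappa)|\le C_k\delta^{1-2/k}(1+|\kappa|)^{2m+1}.
\]
We also have $|\hat q(\kappa)|\le C_l(1+|\kappa|)^{-l}$ for all $l$, since $\mathcal Q$ is bounded. The geometric mean of these bounds, with weights $1-1/k$ and $1/k$ and with $l$ large, yields
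\[
|\hat q(\kappa)|\le C_k\delta^{1-3/k}(1+|\kappa|)^{-n-2}.
\]
Hence $\|q\|_{L^\infty}\le C_k\delta^{1-3/k}$, and we take $k$ with $1-3/k\ge\theta$.

By polarization, the null condition gives $Q(a\otimes\xi^i,b\otimes\xi^i)=0$. The tensors $a\otimes\xi^i$ span $\R^{N(n+1)}$, so we have estimated every component of $Q_1-Q_2$. For null forms of the last type in the theorem we may take $q_{kl}=q_{lk}$, and then $Q(e_k\otimes\xi,e_l\otimes\eta)=q_{kl}\langle\xi,\eta\rangle_M$. So one pair suffices.
\end{proof}

\section{Counterexamples}\label{examples}

\subsection{One Space Dimension}

When $n=1$ waves do not focus, and large gradients can be absorbed.

\begin{prop}
If $n=N=1$, there are $F_1\ne F_2$, compactly supported in $x$ and vanishing at $p=0$, for which \eqref{NLW} has exactly the same solutions.
\end{prop}

\begin{proof}
Take a ball $B(y,4r)\subset\Omega$ and smooth functions $\chi,\tilde\chi,b\ge0$, none identically zero, as follows. The function $\chi$ is supported in $B(y,4r)$ and equals $1$ on $B(y,3r)$, $\tilde\chi$ is supported in $B(y,r)$, and $b$ is supported in $((2r)^{-1/2},\infty)$. Let
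\[
F_1=\chi(x)(p_0-p_1)^3,\qquad F_2=F_1+\tilde\chi(x)b(p_0-p_1).
\]
If $u$ solves either equation, then $w=(\p_{x_0}-\p_{x_1})u$ satisfies $(\p_{x_0}+\p_{x_1})w^2\le-2w^4$ in $B(y,3r)$. For $x\in B(y,r)$, integration along $x+s(1,1)$, $-r\le s\le0$, gives $w(x)^2\le1/(2r)$. So the added term vanishes on $u$.
\end{proof}

\subsection{A Gauge That Is Not Single Valued}

\begin{prop}
Let $n\ge2$ and $N=1$. There are $F_1,F_2$, compactly supported in $x$, with $\D_{F_1}=\D_{F_2}$ and $S_{F_1}=S_{F_2}$, and there are $f_\pm\in\D$ and $y\in\Omega$, such that
\[
u_1^{f_+}(y)=u_1^{f_-}(y),\qquad u_2^{f_+}(y)\ne u_2^{f_-}(y).
\]
In particular, no gauge from $F_1$ to $F_2$ is defined on a set containing the graphs of both $u_1^{f_\pm}$. Moreover, there is a nonempty open set of points $(x,u)$ such that adding to $F_1$ any smooth nonnegative function supported over it leaves the set of solutions unchanged.
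\end{prop}

\begin{proof}
After a translation and a dilation we may assume that $\Omega\supset B_5$, where $B_r$ is the open ball of radius $r$ in $\R^{n+1}$ about $y=0$. Choose $\varrho\in C^\infty$ which is positive away from $0$, equal to $nx_0^2+|x'|^2$ near $0$, and equal to $1$ outside $B_1$. Since $\square\varrho=0$ near $0$, the function $V=\square\varrho/\varrho$ is smooth. Put $\beta=1-\varrho$.

Fix an even integer $k>n+1$. Let $H(u,p)\ge0$ be smooth, equal to $|(u,p)|^k$ outside a compact set, and zero on the ranges of $\pm(\varrho,\nabla\varrho)$. Let $0\le\chi\in C_0^\infty(B_5)$ equal $1$ on $B_4$. For a large parameter $\Lambda$, set
\[
F_1=V(x)u+\chi(x)\bigl(H(u,p)+\Lambda E_1(x,u)\bigr),\qquad E_1=(u^2-\varrho^2)^2.
\]
The functions $\pm\varrho$ solve this equation. Also, $u$ solves it if and only if $u\pm\beta$ solves the equation with nonlinearity
\[
F^\pm(x,u,p)=F_1(x,u\mp\beta,p\mp\nabla\beta)\pm\square\beta.
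\]
Choose a smooth $0\le\mu(u)\le1$ which equals $1$ for $u\ge\frac14$ and $0$ for $u\le-\frac14$. Choose smooth $b(u)\ge0$ and $\chi_1(x)\ge0$ which are positive exactly on $(-\frac12,\frac12)$ and on $B_2$, respectively. Define
\[
F_2=\mu(u)F^++(1-\mu(u))F^-+\Lambda\chi_1(x)b(u).
\]
Then
\begin{equation}\label{branches}
F_2=F^\pm\quad\text{if }\pm u\ge\tfrac12\text{ or }x\notin B_2.
\end{equation}
For $x\in B_4$ and $j=1,2$ we have
\begin{equation}\label{coercive}
F_j\ge c_0|(u,p)|^k-C+\Lambda E_j(x,u),
\end{equation}
with $c_0>0$ and $C$ independent of $\Lambda$, where
\[
E_2=\mu(u)E_1(x,u-\beta)+(1-\mu(u))E_1(x,u+\beta)+\chi_1(x)b(u).
\]

Let $u$ solve the $j$-th equation. Take $\psi\in C_0^\infty(B_4)$ with $0\le\psi\le1$ and $\psi=1$ on $B_3$. Integration by parts and Young's inequality give
\[
\int\psi^k\,\square u\,dx\le C\int\psi|\nabla u|\,dx\le\frac{c_0}2\int\psi^k|\nabla u|^k\,dx+C.
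\]
With \eqref{coercive} this yields
\[
\|u\|_{W^{1,k}(B_3)}^k+\Lambda\int_{B_3}E_j(x,u)\,dx\le C,
\]
uniformly in $u$ and $\Lambda$. Since $k>n+1$, any sequence of solutions with $\Lambda\to\infty$ has a subsequence that converges uniformly on $B_2$ to a continuous function $u_\infty$ with $E_j(x,u_\infty(x))=0$.

If $j=1$, then $u_\infty=\varrho$ or $u_\infty=-\varrho$, because $B_2\setminus\{0\}$ is connected. If $j=2$, then $|u_\infty|\ge\frac12$ on $B_2$, so $u_\infty$ has constant sign. If it is positive, then $E_1(x,u_\infty-\beta)=0$, and $u_\infty$ is either $\beta+\varrho=1$ or $\beta-\varrho$. The latter equals $-1$ outside $B_1$, so $u_\infty=1$. In the same way, a negative limit equals $-1$.

We can therefore fix $\Lambda$ so large that, on $B_2$, each solution of the first equation is within $\frac14$ of one of the functions $\pm\varrho$, and each solution of the second is within $\frac14$ of one of the constants $\pm1$. By \eqref{branches}, the map $u\mapsto u\pm\beta$, with the corresponding sign, is a bijection between the two sets of solutions. It preserves the Cauchy data at both ends of the slab. Hence $\D_{F_1}=\D_{F_2}$ and $S_{F_1}=S_{F_2}$. For $f_\pm=(\pm1,0)$ we have $u_1^{f_\pm}=\pm\varrho$, which vanish at $0$, while $u_2^{f_\pm}=\pm1$.

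The choice of $\Lambda$ used only the inequality \eqref{coercive}, which persists when a nonnegative function is added to $F_1$. So the last assertion holds for the set $B_2\times\{|u|>1+\max\varrho\}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFO} S. Alexakis, A. Feizmohammadi and L. Oksanen, \emph{Lorentzian Calder\'on problem under curvature bounds}, Invent. Math. 229 (2022), 87--138.

\bibitem{AS} S. Alexakis and A. Shao, \emph{Global uniqueness theorems for linear and nonlinear waves}, J. Funct. Anal. 269 (2015).

\bibitem{CR} R. Carles and J. Rauch, \emph{Focusing of spherical nonlinear pulses in $\R^{1+3}$, III. Sub and supercritical cases}, arXiv:math/0212288.

\bibitem{CLZ} X. Chen, S. Lu and R. Zhang, \emph{Unique inversion of smooth nonlinearity in semilinear wave equations on Lorentzian manifolds}, arXiv:2607.17501.

\bibitem{Den} N. Dencker, \emph{On the propagation of polarization sets for systems of real principal type}, J. Funct. Anal. 46 (1982).

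\bibitem{GO} S. Gomes and L. Oksanen, \emph{The Lorentzian Calder\'on problem on vector bundles}, arXiv:2512.19601.

\bibitem{Gue} O. Gu\`es, \emph{D\'eveloppement asymptotique de solutions exactes de syst\`emes hyperboliques quasilin\'eaires}, Asymptotic Anal. 6 (1993).

\bibitem{Hor4} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators IV}, Springer, 1985.

\bibitem{HorN} L. H\"ormander, \emph{Lectures on Nonlinear Hyperbolic Differential Equations}, Springer, 1997.

\bibitem{Isa} V. Isakov, \emph{On uniqueness in inverse problems for semilinear parabolic equations}, Arch. Rational Mech. Anal. 124 (1993).

\bibitem{JNS} D. Johansson, J. Nurminen and M. Salo, \emph{Inverse problems for semilinear elliptic PDE with a general nonlinearity $a(x,u)$}, arXiv:2312.12196.

\bibitem{JMR} J.-L. Joly, G. M\'etivier and J. Rauch, \emph{Focusing at a point and absorption of nonlinear oscillations}, Trans. Amer. Math. Soc. 347 (1995).

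\bibitem{KT} M. Keel and T. Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. 120 (1998).

\bibitem{KLU} Y. Kurylev, M. Lassas and G. Uhlmann, \emph{Inverse problems for Lorentzian manifolds and non-linear hyperbolic equations}, Invent. Math. 212 (2018).

\bibitem{LLPT} M. Lassas, T. Liimatainen, L. Potenciano-Machado and T. Tyni, \emph{Uniqueness, reconstruction and stability for an inverse problem of a semi-linear wave equation}, J. Differential Equations 337 (2022), 395--435.

\bibitem{Nat} J. Nathe, \emph{Recovery of a null form in the wave equation from scattering data}, arXiv:2607.28917.

\bibitem{NSB} J. Nathe and A. S\'a Barreto, \emph{The recovery of semilinear potentials satisfying null conditions from scattering data}, arXiv:2601.15997.

\bibitem{PS} G. Ponce and T. Sideris, \emph{Local regularity of nonlinear wave equations in three space dimensions}, Comm. Partial Differential Equations 18 (1993).

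\bibitem{SS} A. S\'a Barreto and P. Stefanov, \emph{Recovery of a general nonlinearity in the semilinear wave equation}, arXiv:2107.08513.

\bibitem{Str} R. Strichartz, \emph{Restrictions of Fourier transforms to quadratic surfaces and decay of solutions of wave equations}, Duke Math. J. 44 (1977).

\bibitem{UZ} G. Uhlmann and Y. Zhang, \emph{Inverse boundary value problems for wave equations with quadratic nonlinearities}, arXiv:2104.08386.

\bibitem{WZ} Y. Wang and T. Zhou, \emph{Inverse problems for quadratic derivative nonlinear wave equations}, arXiv:1612.04437.

\end{thebibliography}

\end{document}
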